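\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\var}{\mathbf{var}}
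\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clos}{clos}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}

\title[Dynamically stable minimal boundaries]{A regularity theorem for\\ dynamically stable minimal boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an $n$-dimensional stationary varifold of unit density which separates two phases in a strictly convex domain of $\R^{n+1}$. We prove that either $\Gamma$ is smooth outside a closed set of dimension at most $n-7$, or there is a Brakke flow with fixed boundary which starts from $\Gamma$, attains its initial datum continuously, and moves at once. Nothing is assumed about tangent cones or about the second variation, and the dimension bound is optimal. In particular, for $n\le 6$ every singularity causes non-uniqueness of the flow. For two phases and in these dimensions, this answers a question of Stuvard and Tonegawa.

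\smallskip
\noindent\textsc{Keywords:} mean curvature flow, stationary varifolds, dynamical stability, regularity.

\noindent\textsc{AMS Math Subject Classification (2020):} 53E10 (primary), 49Q20, 49Q05.
\end{abstract}

\maketitle

\section{Introduction}

A minimal hypersurface is a time-independent solution of the mean curvature flow (MCF). If it has singularities, other solutions may have the same initial datum: two crossing segments, for instance, can separate into two smooth arcs. The purpose of this paper is to show that, for minimal hypersurfaces which separate two phases, such a second solution always exists unless the singular set is as small as that of an area minimizer. We work with Brakke flows \cite{Bra} with fixed boundary, as introduced by Stuvard and Tonegawa in \cite{ST21}. They called a stationary varifold \emph{dynamically stable} if no non-trivial Brakke flow starts from it. They asked for the regularity properties of such varifolds, and expected them to minimize area in some local sense; see \cite[Section 7]{ST21} and question $(\mathcal Q')$ of \cite{ST25}.

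The following hypotheses are in force throughout.

\begin{assumption}\label{ass}
An integer $n\ge1$ is fixed.
\begin{itemize}
\item[(A1)] $U\subset\R^{n+1}$ is a bounded, strictly convex domain of class $C^2$.
\item[(A2)] $\Gamma\subset U$ is countably $n$-rectifiable, $\Ha^n(\Gamma)<\infty$, and $\var(\Gamma,1)$ is a stationary varifold in $U$ with support $\Gamma$.
\item[(A3)] $U\setminus\Gamma$ is the disjoint union of two non-empty open sets $E_1,E_2$, and $\Ha^n(\Gamma\setminus\pa^*E_1)=0$.
\item[(A4)] The set $\pa\Gamma:=(\clos\Gamma)\setminus U$ is $\Ha^n$-negligible, and it lies in the closure of $(\clos E_i)\setminus(U\cup\pa\Gamma)$ for $i=1$ and for $i=2$.
\end{itemize}
\end{assumption}

\noindent
This is the setting of \cite{ST21,ST25} with two phases, together with the mild requirement $\Ha^n(\pa\Gamma)=0$. Condition (A3) says that $\Gamma$ is a cycle mod $2$ in $U$. It allows self-intersections, branch points, junctions of any even number of sheets, and accumulation of topology. Our main result is the following.

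\begin{theoremletter}\label{thm:A}
Suppose that $n\le6$ and $\Gamma$ has a singular point, or that $n\ge7$ and the singular set of $\Gamma$ has Hausdorff dimension larger than $n-7$. Then there is a Brakke flow $\{V_t\}_{t\ge0}$ with fixed boundary $\pa\Gamma$ such that
\[
\lim_{t\downarrow0}\|V_t\|=\|V_0\|=\Ha^n\mres\Gamma,\qquad \|V_t\|(U)<\Ha^n(\Gamma)\quad\text{for all }t>0 .
\]
\end{theoremletter}

\noindent
The flow does not merely discard pieces of $\Gamma$: one of the two phases retreats, and its volume changes continuously. The statement is also local; see Theorems \ref{thm:exist} and \ref{thm:reg}. Read in the other direction, Theorem \ref{thm:A} is a regularity theorem. A dynamically stable $\Gamma$ is real analytic, and therefore locally area minimizing, outside a closed set of dimension at most $n-7$. This cannot be improved, and in low dimensions it characterizes dynamical stability.

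\begin{theoremletter}\label{thm:B}
Let $n\le 6$, and suppose that near $\pa\Gamma$ the set $\clos\Gamma$ is a smooth hypersurface with boundary $\pa\Gamma$. Then $\Gamma$ is dynamically stable if and only if it has no singular points. For every $n\ge7$ there is a dynamically stable $\Gamma$ whose singular set has dimension $n-7$.
\end{theoremletter}

We now describe the closest earlier work. Stuvard and Tonegawa \cite{ST25} obtained the conclusion of Theorem \ref{thm:A} when the blow-ups at some point converge, at a suitable logarithmic rate, to a plane of multiplicity at least two. Motegi \cite{Mot} removed the rate, and needs only that all tangent cones at a singular point are close to one plane. Both papers allow any number of phases. Both rest on Brakke's expanding holes lemma, which confines them to almost flat singularities. A regular minimal cone which does not minimize area is the initial datum of a non-trivial self-expander \cite{IlmL,Ding}. For $2\le n\le6$, Chodosh, Daniels-Holgate and Schulze \cite{CDS} showed that a hypersurface with an isolated singularity modeled on a smooth cone fattens exactly when the cone does. All these results start from information on the singularity which is not available for a general stationary varifold. For arbitrary stationary integral varifolds, the bound $n-1$ on the dimension of the singular set is the main result of the recent preprint \cite{OAI}, which we do not use.

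The bound $n-7$ is familiar from the theory of stable hypersurfaces of Schoen--Simon \cite{SS} and Wickramasekera \cite{Wic}, and Ilmanen, Sternberg and Ziemer \cite{ISZ} obtained it for almost every level set of the long-time limit of a level set flow with Dirichlet data. The theorem of \cite{Wic} is an ingredient of our proof, but it cannot be applied to $\Gamma$ itself. Dynamical stability does not imply that the second variation is non-negative, as an unstable catenoid shows. Moreover, \cite{Wic} assumes the absence of classical singularities, which is part of what has to be proved here.

Our argument uses the comparison principle. We do not treat three or more phases, where triple junctions must be allowed; see Remark \ref{rmk:open}.

\section{Definitions, Notation, and Main Results}

\subsection{Basic notation}
Open balls are denoted $B_r(p)$, with $B_r:=B_r(0)$, and $|E|$ is the Lebesgue measure of $E$. We write $\one_E$ for the characteristic function of $E$, $\pa^*E$ for its reduced boundary and $\|\nabla\one_E\|$ for its perimeter measure. Much of the argument takes place in $\R^{n+2}$, whose points are $p=(x,z)\in\R^{n+1}\times\R$, and we set
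\[
m:=n+1 .
\]
For a hypersurface with unit normal $\nu$ we put $A:=D\nu$ and $H:=\tr A$. Along a smooth MCF, $\pa_t$ is the derivative following the normal motion, $\nabla$ and $\Delta$ are tangential, and $\Box:=\pa_t-\Delta$. The area element decreases at the rate $H^2$, and
\begin{equation}\label{evol}
\pa_t\nu=\nabla H,\qquad \Box\nu=|A|^2\nu,\qquad \Box A=|A|^2A,\qquad \Box H=|A|^2H .
\end{equation}

\subsection{Varifolds}
We refer to \cite{All,Sim} for varifolds. A rectifiable set $\Sigma$ is identified with its unit density varifold $\var(\Sigma,1)$. The regular part $\Reg V$ consists of the points near which $\spt\|V\|$ is a smooth embedded hypersurface, and $\Sing V$ is the rest of the support.

\begin{definition}
A \emph{stationary boundary} in an open set $\Omega\subset\R^{n+1}$ is a set $\Sigma$ such that $\var(\Sigma,1)$ is stationary in $\Omega$ with support $\Sigma$, and $\Ha^n\mres\Sigma=\|\nabla\one_E\|$ in $\Omega$ for some $E\subset\Omega$. We take $E$ to be a union of components of $\Omega\setminus\Sigma$ and call it a \emph{phase} of $\Sigma$. A subset of $\R^{n+1}$ is \emph{small} if it is empty when $n\le6$, and has Hausdorff dimension at most $n-7$ when $n\ge7$.
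\end{definition}

By Allard's theorem, a stationary boundary satisfies $\Ha^n(\Sing\Sigma)=0$. Near a regular point a phase occupies exactly one side of $\Sigma$, and so $\Omega\cap\pa E=\Sigma$.

A \emph{classical singularity} of a stationary varifold is a point near which the support is a union of three or more $C^{1,\alpha}$ hypersurfaces with boundary, which meet only along their common boundary. By Hopf's lemma their tangent half-spaces are distinct. We shall use the following two results.

\begin{theorem}[Wickramasekera \cite{Wic}]\label{thm:wic}
Let $V$ be a stationary integral $m$-varifold in an open subset of $\R^{m+1}$. Suppose that $V$ has no classical singularities, and that $\int_{\Reg V}|A|^2\psi^2\le\int_{\Reg V}|\nabla\psi|^2$ for all $\psi\in C^1_c(\Reg V)$. Then $\Sing V$ is empty if $m\le 6$, discrete if $m=7$, and of dimension at most $m-7$ if $m\ge8$. If moreover $V$ is close enough in a ball to a hyperplane of given multiplicity, then in a smaller concentric ball it is a sum of smooth minimal graphs.
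\end{theorem}

\begin{theorem}[Ilmanen \cite{Ilm96}]\label{thm:ilm}
Let $n\geq 2$. If the supports of two stationary $n$-varifolds in an open subset of $\R^{n+1}$ meet in an $\Ha^{n-2}$-negligible set, then they are disjoint.
\end{theorem}

\subsection{Brakke flow}
Following \cite{ST21}, a \emph{Brakke flow with fixed boundary} $\pa\Gamma$ is a family $\{V_t\}_{t\ge0}$ of $n$-varifolds in $U$ with the following properties. For a.e.\ $t$, $V_t$ is integral and its first variation is represented by a mean curvature vector $h$. For $0\le t_1<t_2$ and non-negative $\phi\in C^1_c(U\times[0,\infty))$,
\begin{equation}\label{brakke}
\|V_t\|(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\phi|h|^2+D\phi\cdot h+\pa_t\phi\big)\,d\|V_t\|\,dt .
\end{equation}
Finally, for all $t\ge0$,
\begin{equation}\label{fixed}
\|V_t\|(U)+\int_0^t\!\!\int|h|^2\,d\|V_s\|\,ds\le\|V_0\|(U),\qquad (\clos\spt\|V_t\|)\setminus U=\pa\Gamma .
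\end{equation}

\begin{definition}
Such a flow \emph{starts from} $\Gamma$ if $\lim_{t\downarrow0}\|V_t\|=\|V_0\|=\Ha^n\mres\Gamma$ and, like the flows constructed in \cite{ST21}, it is supported in $\conv(\clos\Gamma)$. We call $\Gamma$ \emph{dynamically stable} if every flow starting from $\Gamma$ satisfies $\|V_t\|=\|V_0\|$ for all $t$.
\end{definition}

\subsection{Main results}
The first statement provides two flows, one on each side of $\Gamma$. Either of them may be constant.

\begin{theorem}\label{thm:exist}
For $i=1,2$ there are a Brakke flow $\{V^i_t\}_{t\ge0}$ with fixed boundary $\pa\Gamma$ which starts from $\Gamma$, and a non-increasing family of sets $E_i(t)$ with $E_i(0)=E_i$, such that for $0\le s<t$:
\begin{enumerate}
\item $\|\nabla\one_{E_i(t)}\|\le\|V^i_t\|$ in $U$;
\item $|E_i(s)\setminus E_i(t)|\le\Ha^n(\Gamma)\sqrt{t-s}$;
\item $\|V^i_t\|(U)\le\Ha^n(\Gamma)-|E_i\setminus E_i(t)|^2/(t\,\Ha^n(\Gamma))$.
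\end{enumerate}
\end{theorem}

The substance of the paper is the second statement.

\begin{theorem}\label{thm:reg}
The flows of Theorem \ref{thm:exist} can be chosen with the following property. If $W\subset U$ is open and, for some $T>0$,
\begin{equation}\label{pinned}
|W\cap E_i\setminus E_i(T)|=0\qquad\text{for }i=1,2,
\end{equation}
then $W\cap\Sing\Gamma$ is small. Moreover, at every point of $W\cap\Gamma$ some tangent cone is stable and has a small singular set.
\end{theorem}

\subsection{General strategy and structure of the paper}
Section \ref{sec:prelim} contains the preliminaries. In Section \ref{sec:exist} we obtain the two flows as limits of smooth mean convex flows in $\R^{n+2}$, by the elliptic regularization of \cite{ES,Ilm94,Wh15}.

Hypothesis \eqref{pinned} carries no rate, and the first task of Section \ref{sec:slow} is to extract one. The displacement of the approximate flow at a fixed regular point tends to zero. Since $\sum k^{-2}<\infty$, it must stay between $e^{-2\ell}$ and $e^{-\ell}$, with $\ell=2^k$, for a time at least $k^{-2}$, for some large $k$. On this time interval the equation for $\log H$ gives an approximate stability inequality at scales below $\ell^{-3/5}$. This is a parabolic form of the argument in \cite{FCS}. We then show that, at every point and down to the scale $\exp(-\ell^{3/4})$, the part of the flow where this inequality applies reproduces $\Gamma$ with the right multiplicity.

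In Section \ref{sec:cones} we deduce that all cones which appear in this long range of scales satisfy the hypotheses of Theorem \ref{thm:wic}. Such a cone could still be a multiple plane. In that case the flow would contain two sheets whose distance is at most $\exp(-\ell^{3/4})$, and we show that they could not separate before reaching a macroscopic scale. Both this step and the comparison with $\Gamma$ use a differential inequality for the sum of the curvatures of the largest inner and outer tangent balls (Lemma \ref{lem:S}). The proofs are completed in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mean convex approximation of a phase}

\begin{lemma}\label{lem:exhaust}
Let $\Omega$ be a bounded convex domain of class $C^2$. Let $\Sigma$ be a stationary boundary in $\Omega$ with $\Ha^n(\Sigma)<\infty$ and $\Ha^n((\clos\Sigma)\setminus\Omega)=0$, and let $E$ be a phase. For every $\eps>0$ there is an open set $D\Subset E$, with smooth and strictly mean convex boundary, such that
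\[
\{x\in E:\dist(x,\pa E)\ge\eps\}\subset D,\qquad \Ha^n(\pa D)\le\Ha^n(\pa E)+\eps .
\]
As $\eps\to0$, $\Ha^n\mres\pa D$ converges to $\Ha^n\mres\pa E$ in $\R^{n+1}$.
\end{lemma}

\begin{proof}
The hypotheses imply that $\Ha^n(\pa E)$ equals the perimeter $P(E)$ of $E$ in $\R^{n+1}$. Hence the last claim follows from the others by lower semicontinuity. Let $d:=\dist(\cdot,\pa E)$. The measure $\Ha^n\mres(\Sigma\cup\pa\Omega)$ has density ratios bounded below on $\pa E$, so $|\{d<a\}|/a\to2P(E)$ as $a\to0$ by \cite[Theorem 2.104]{AFP}. By the coarea formula each side of $\pa E$ contributes at least $P(E)$ in the limit, hence exactly $P(E)$. Therefore
\begin{equation}\label{mink}
a^{-1}|E\cap\{a<d<2a\}|\to P(E).
\end{equation}

In $E$ the function $d$ is locally semiconcave, with $D^2d\le d^{-1}\mathrm{Id}$. We claim that $\tr D^2d(x)\le0$ at each point $x\in E$ of second order differentiability. Let $q\in\pa E$ be nearest to $x$. If $q\in\pa\Omega$, the concave function $\dist(\cdot,\pa\Omega)$ touches $d$ from above at $x$. If $q\in\Sigma$, the restriction of $d(\cdot+x-q)$ to $\Sigma$ has a maximum at $q$. If the trace were positive, a slightly lowered Taylor polynomial would define a strictly mean convex domain which contains $\Sigma$ near $q$ and has $q$ on its boundary. This contradicts the maximum principle \cite{SW}, and the claim follows.

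Up to a positive factor, the eigenvalues of $D^2(d^{-n})$ at $x$ are $(n+1)/d$ and $n$ numbers which are at least $-1/d$ and have non-negative sum. So its trace on every $n$-plane is non-negative. As $d^{-n}$ is locally semiconvex, this also holds in the sense of distributions. Mollifying at scale $\delta$ and adding $\delta|x|^2$, we get a smooth function $g_\delta$ on $E\cap\{d\geq a/2\}$ whose Hessian has positive trace on every $n$-plane. There $g_\delta^{-1/n}\to d$ uniformly and in $W^{1,1}$. Take $a$, and then $\delta$, small. By \eqref{mink}, the coarea formula and Sard's theorem, some $s\in(a,2a)$ makes $D:=E\cap\{d>a/2,\ g_\delta^{-1/n}>s\}$ as required.
\end{proof}

\subsection{Translating graphs}
Let $D\subset\R^{n+1}$ be bounded, smooth and strictly mean convex, and let $\lambda\ge1$. The equation
\begin{equation}\label{trans}
\Big(\delta_{ik}-\frac{u_iu_k}{\lambda^{-2}+|Du|^2}\Big)u_{ik}=-1
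\end{equation}
obeys the comparison principle, and has a solution $u\in C^\infty(D)\cap C(\clos D)$ for arbitrary continuous boundary values (\cite{Ser}; see also \cite{Zhou}). Affine functions are subsolutions, and the functions $c-|x|^2/2n$ are supersolutions. For $t\in\R$ we split $D\times\R$ into
\[
K_t:=\{z<\lambda(u-t)\},\qquad M_t:=\{z=\lambda(u-t)\},\qquad \cR_t:=\{z>\lambda(u-t)\}.
\]
Equation \eqref{trans} says that $\{M_t\}$ is a MCF. Its slices foliate $D\times\R$. Their upward unit normal $\nu$ is independent of $z$ and satisfies
\[
\operatorname{div}\nu=H=\lambda\,\nu\cdot e_z=(\lambda^{-2}+|Du|^2)^{-1/2}>0 .
\]
In particular $\int_DH\le\Ha^n(\pa D)$. For every compactly supported Lipschitz function $\phi\ge0$ on $\R^{n+2}$ we have
\begin{equation}\label{flux}
\int_{M_t}\phi+\int_{\cR_t}(\phi H+D\phi\cdot\nu)\le\int_{(\pa D\times\R)\cap\clos\cR_t}\phi .
\end{equation}
Indeed, apply the divergence theorem to $\phi\nu$ in the part of $\cR_t$ over an inner parallel set of $D$, use $|\nu|=1$, and pass to the limit. Since $M_t$ moves with speed $H$, we also have
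\begin{equation}\label{sweep}
\int_{\cR_t\setminus\cR_s}f=\int_s^t\!\!\int_{M_{t'}}fH\,dt'\qquad\text{for }f\ge0 .
\end{equation}

\subsection{Inner and outer tangent balls}
Let $\{M_t\}$ be a smooth, properly embedded, possibly disconnected MCF in an open set $O\subset\R^{n+2}$, with unit normal $\nu$. Given $\ell>0$, at points $p\in M_t$ with $\dist(p,\pa O)>2/\ell$ we define
\[
\mu^\pm(p,t):=\max\Big\{\ell,\ \sup_{q\in M_t\setminus\{p\}}\pm\frac{2(p-q)\cdot\nu(p)}{|p-q|^2}\Big\},\qquad S:=\mu^++\mu^- .
\]
Only points with $|p-q|\le2/\ell$ matter. The quotient is smooth in polar coordinates about the diagonal, so $\mu^\pm$ are locally Lipschitz in $(p,t)$. Also $-\mu^-\le A\le\mu^+$.

The evolution of $\mu^\pm$ was found in \cite{And,ALM}, and Brendle \cite{Bre} gained a gradient term whose coefficient depends on $A$. The point of the next lemma is that this dependence cancels in the sum.

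\begin{lemma}\label{lem:S}
For every $\eps\ge0$ the function $f:=-\log(S^{-1}+\eps)$ satisfies
\[
\Box f\le|A|^2-|\nabla f|^2
\]
in the sense of distributions.
\end{lemma}

\begin{proof}
Let a smooth function $\Phi$ touch $\mu^+$ from above at $(p,t)$, and put $\cB:=\Phi\,\mathrm{Id}-A\ge0$. We claim that there is a tangent vector $b$ such that, at $(p,t)$,
\begin{equation}\label{visc}
\nabla\Phi=-\cB b,\qquad \Box\Phi\le|A|^2\Phi-2\cB(b,b).
\end{equation}
If $\mu^+(p,t)=\ell$, then $\Phi$ has a local minimum and we take $b=0$.

Suppose next that $\mu^+(p,t)$ is attained at some $q\ne p$. With $w:=p-q$, the two-point function $Z:=\frac12\Phi(p,t)|w|^2-w\cdot\nu(p)$ has a local minimum equal to zero. Let $\{e_i\}$ be an orthonormal basis of $T_pM_t$, and set $b_i:=2w\cdot e_i/|w|^2$. Differentiation in $p$ gives $\nabla\Phi=-\cB b$. Differentiation in $q$ shows that $\nu(p)-\Phi w$, which is the reflection of $\nu(p)$ across $w^\perp$, is normal at $q$. Hence the reflected vectors $e_i':=e_i-b_iw$ form an orthonormal basis of $T_qM_t$. Let $\pa_i$ be the derivative along the pair of geodesics with velocities $(e_i,e_i')$, and let $\mathcal L:=\pa_t-\sum\pa_i^2$. Then $\pa_iw=b_iw$, $\mathcal Lw=0$ and $\mathcal L\nu=|A|^2\nu$. Therefore
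\[
0\ge\frac{2\mathcal LZ}{|w|^2}=\Box\Phi-2\Phi|b|^2-4\nabla\Phi\cdot b-|A|^2\Phi+2A(b,b)=\Box\Phi-|A|^2\Phi+2\cB(b,b).
\]

In the remaining case $\Phi(p,t)$ is the largest principal curvature; compare \cite{BCD}. Let $e$ be any unit vector in $\ker\cB$. Along the geodesic with velocity $e$, the quotient which defines $\mu^+$ equals $\Phi+\frac s3\nabla A(e,e,e)+O(s^2)$, so $\nabla A(e,e,e)=0$. Since $\cB\ge0$ nearby, $\nabla\Phi=\nabla A(e,e,\cdot)$. Thus $\nabla\Phi\perp\ker\cB$, and $\nabla\Phi=-\cB b$ for some $b\perp\ker\cB$. Fix $e$ and extend it to a tangent field $Y$ with $\nabla_XY=-(X\cdot e)b$ at $(p,t)$. The Codazzi equations give $\nabla_e\cB(e,b)=\cB(b,b)$. As $\cB(Y,Y)$ has a minimum at $(p,t)$,
\[
0\ge\Box\big(\cB(Y,Y)\big)=\Box\Phi-|A|^2\Phi+4\nabla_e\cB(e,b)-2\cB(b,b),
\]
and \eqref{visc} is proved.

For a smooth tangent field $X$ we have $\cB(b+X,b+X)\ge0$. So \eqref{visc}, and the same statement for $-\nu$, show that
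\[
\Box\mu^\pm\le|A|^2\mu^\pm-4\nabla\mu^\pm\cdot X+2\mu^\pm|X|^2\mp2A(X,X)
\]
in the viscosity sense. These inequalities are linear with smooth coefficients, so they hold in the sense of distributions \cite{Ish}. We add them and let $X$ tend boundedly and almost everywhere to $\nabla S/S$. The result is $\Box S\le|A|^2S-2|\nabla S|^2/S$, that is, $\Box S^{-1}\ge-|A|^2S^{-1}$. The chain rule concludes the proof.
\end{proof}

\begin{remark}\label{rmk:graph}
Suppose that $M_t$ is the boundary in $O$ of an open set with outer normal $\nu$, and that $S\le K$ at $p$ and $p'$. The inner ball of radius $1/K$ tangent at either point is disjoint from the outer ball tangent at the other. Adding the two resulting inequalities for the squared distances of the centers gives $|\nu(p)-\nu(p')|\le K|p-p'|$. Also $2|(p-p')\cdot\nu(p)|\le K|p-p'|^2$. Hence, if $Ks$ is small, the part of $\{S\le K\}$ in any ball of radius $s$ lies in one graph over a hyperplane, with Lipschitz constant at most $CKs$.
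\end{remark}

\section{Existence of the one-sided flows}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We fix $i$ and drop it from the notation. Let $D_j\Subset E$ be given by Lemma \ref{lem:exhaust} with $\eps=1/j$. Let $u_j$ solve \eqref{trans} in $D_j$, with $\lambda_j=j$ and with boundary values $(j\dist(\cdot,\Gamma)-1)_+$. On any given compact subset of $U$ these values vanish for large $j$. Comparison with affine functions gives
\begin{equation}\label{hull}
u_j\ge\big(j\dist(\cdot,\conv(\clos\Gamma))-1\big)_+ .
\end{equation}

Use \eqref{flux} with a smooth $\phi=\phi(z)\ge0$ of compact support and integral one. The term $D\phi\cdot\nu=\phi'H/\lambda_j$ contributes $O(1/j)$. The relevant part of $\pa D_j$ lies within distance $O(1/j)$ of $\Gamma$, and $\Ha^n(\clos\Gamma)=\Ha^n(\Gamma)$. By Lemma \ref{lem:exhaust} and \eqref{sweep} we obtain, uniformly for $t$ bounded above,
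\begin{equation}\label{energy}
\int_{M^j_t}\phi+\int_{-\infty}^t\int_{M^j_s}\phi H^2\,ds\le\Ha^n(\Gamma)+o(1).
\end{equation}
Here $M^j_s$ misses $\spt\phi$ for $s<-C/j$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{volume}
\Big(\int_{\cR^j_t\setminus\cR^j_s}\phi\Big)^2\le(t-s)\big(\Ha^n(\Gamma)+o(1)\big)\int_s^t\!\!\int_{M^j_{t'}}\phi H^2\,dt' .
\end{equation}
Since $|Du_j|\le1/H$, \eqref{sweep} and \eqref{energy} bound the functions $\min\{u_j,t\}\one_{D_j}$ in $BV$. Along a subsequence $u_j\to u$ almost everywhere, with $u\colon E\to[0,\infty]$. We put $E(t):=\{u>t\}$ for $t>0$. By \eqref{energy} and \eqref{volume}, $|\{u=t\}|=0$ for every $t\geq0$, and (2) holds. In particular $K^j_t\to E(t)\times\R$ locally in measure for each $t>0$.

For $t>0$, the boundary of $M^j_t$ leaves every compact subset of $U\times\R$. By the compactness theorem for integral Brakke flows \cite{Ilm94}, a further subsequence converges to a Brakke flow in $U\times\R$ for $t>0$. Translating $M^j_t$ by $ae_z$ amounts to shifting time by $a/\lambda_j$. So, as in \cite[Section 8]{Ilm94}, the limit equals $V_t\times\R$ for all but countably many $t$, where $\{V_t\}_{t>0}$ is an integral Brakke flow in $U$. We normalize $\|V_t\|$ to be continuous from the right, and set $V_0:=\var(\Gamma,1)$. Lower semicontinuity gives (1) and, by \eqref{energy}, the inequality in \eqref{fixed}. Combining \eqref{energy} with \eqref{volume} for $s=-C/j$ gives (3).

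By (1), (2) and $\|V_t\|(U)\le\Ha^n(\Gamma)$ we have $\|V_t\|\to\|V_0\|$ as $t\downarrow0$. Hence \eqref{brakke} holds for $t_1=0$ as well. By \eqref{hull}, $V_t$ is supported in $\conv(\clos\Gamma)$, and $E(t)$ agrees with $E$ outside this set. Strict convexity gives $\conv(\clos\Gamma)\setminus U=\pa\Gamma$. By (A4), $\one_{E(t)}$ is not constant on $U\cap B_r(x)$ for any $x\in\pa\Gamma$ and $r>0$. Together with (1), this proves the boundary condition in \eqref{fixed}.
\end{proof}

We use the same subsequence for both phases. Theorem \ref{thm:reg} will be proved for these flows.

\section{Estimates on a slow time interval}\label{sec:slow}

In this section and the next we assume \eqref{pinned}. After a parabolic dilation, which multiplies all $\lambda_j$ by one constant, we may suppose that $T>5$. Let $B\Subset W$ be an open ball with $\Ha^n(\Gamma\cap\pa B)=0$, and let $Q:=B\times(-1,1)$. Let $\bar u_j$ be equal to the functions of Section \ref{sec:exist} on their two domains, one in each phase, and to zero elsewhere. For large $j$, $\bar u_j$ is continuous on $\clos B$ and vanishes near $\Gamma\cap\clos B$. By \eqref{pinned},
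\begin{equation}\label{ubar}
|B\cap\{\bar u_j<5\}|\to0 .
\end{equation}

\subsection{Approximation of a part of $\Gamma$}
We first show that every stationary boundary contained in $\Gamma$ inherits approximate flows which hardly move. From now on $D_j$, $u_j$ and $M^j_t$ refer to these new flows.

\begin{lemma}\label{lem:approx}
Let $\Sigma\subset\Gamma$ be a stationary boundary in $B$ with phase $E$, let $\hat\Sigma:=\Sigma\times\R$, and let $y\in\Reg\Sigma$. There are solutions $u_j\ge0$ of \eqref{trans}, with parameter $\lambda_j$ and in domains $D_j\Subset E$, with the following properties.
\begin{enumerate}
\item On any compact subset of $B$, the boundary values of $u_j$ vanish for large $j$.
\item $\Ha^m(M^j_t\cap Q)\le C$, and $\int_1^4\int_{M^j_t\cap Q}H\,dt\to0$. If $t_j\to t\in(0,5)$, then $M^j_{t_j}\to\hat\Sigma$ as varifolds in $Q$.
\item On compact subsets of $Q\times(0,5)$, the flows $M^j_t$ have uniformly bounded area ratios and lie within distance $o(1)$ of $\hat\Sigma$. Near $\Reg\hat\Sigma$ they converge smoothly, with multiplicity one.
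\item If $b_j(t)>0$ is the height of $M^j_t$, as a normal graph, above $p_0:=(y,0)$, then $a_j:=\max_{\pa D_j}\dist(\cdot,\pa E)=o(b_j(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$. Take $D$ from Lemma \ref{lem:exhaust}, with $\eps$ so small that $\bar u_j$ vanishes within distance $\eps$ of $\Sigma$. Let $u$ solve \eqref{trans} in $D$ with boundary values $\bar u_j$. Then $u\ge0$. Comparison on the intersections of $D$ with the two domains of Section \ref{sec:exist} gives $u\ge\bar u_j$. Also $u\le N$, with $N$ independent of $D$.

Near $y$ the function $d:=\dist(\cdot,\Sigma)$ is smooth up to the boundary of $E$, and superharmonic. Let $s$ be small, and consider the usual logarithmic barrier \cite[Chapter 14]{GT}
\[
c\log(1+Kd)+Ns^{-2}|x-y|^2\qquad\text{on } D\cap B_s(y)\cap\{d<d_0\}.
\]
When its gradient is large, the left side of \eqref{trans} is at most $C(N,s)-(Cc\lambda_j^2)^{-1}$. We choose $c$ small, then $d_0$ small, and then $K$ large. The barrier is then a supersolution which dominates $u$ on the boundary of its domain. So there is $\beta_j\in(0,1)$, independent of $D$, such that $u<1$ in $D\cap B_{\beta_j}(y)$. We fix $D_j$ by requiring in addition that $\eps\le\beta_j/j$. This gives (1). It also gives (4) once $b_j$ is defined, since $b_j(1)\ge\beta_j$.

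The area bound in (2) follows from \eqref{flux}. By \eqref{ubar}, $|Q\cap\cR^j_t|\to0$ for $t<5$, and \eqref{sweep} gives the claim on $H$. Moreover $K^j_{t_j}\to E\times\R$ in measure in $Q$, while \eqref{flux} gives $\limsup\int_{M^j_{t_j}}\phi\le\int_{\hat\Sigma}\phi$ for $0\le\phi\in C^1_c(Q)$. So the perimeter measures converge, and Reshetnyak's theorem yields convergence as varifolds. Finally, (3) follows from (2), Huisken's monotonicity formula \cite{Hui} and White's local regularity theorem \cite{Wh05}.
\end{proof}

\subsection{Choice of the time interval}
We usually omit the index $j$. Constants are independent of $j$, the symbol $o(\cdot)$ refers to $j\to\infty$, and statements are meant for large $j$. Fix $s>0$ such that $B_{4s}(p_0)\Subset Q$ meets $\hat\Sigma$ in an almost flat disk.

\begin{lemma}\label{lem:window}
There are integers $k=k_j\to\infty$ and intervals $I=I_j\subset[2,4]$ of length $\tau:=k^{-2}$ such that, with $\ell:=2^k$,
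\[
e^{-3\ell}\le H\le e^{-\ell/2},\qquad \dist(\cdot,\hat\Sigma)\le e^{-\ell/2}\qquad\text{on }M_t\cap B_s(p_0),\quad t\in I .
\]
\end{lemma}

\begin{proof}
Fix $t_0\in(0,1]$. For $t\in[t_0/2,9/2]$, $M_t$ is the normal graph of a function $w>0$ over $\hat\Sigma\cap B_{3s}(p_0)$, and $\pa_tw=(1+o(1))H>0$. Both $w$ and $\pa_tw$ solve linear, uniformly parabolic equations with bounded coefficients. By the Harnack inequality, each of them satisfies
\begin{equation}\label{harnack}
f(p,t)\le\exp\Big(\frac{C(t_0)}{t'-t}\Big)f(p',t'),\qquad p,p'\in\hat\Sigma\cap B_{2s}(p_0),\quad t_0\le t<t'\le4 .
\end{equation}

We claim that $b(t_0)\le b(2)/2$ for some $t_0$ independent of $j$. Let $\beta$ be the supremum of $w(\cdot,1)$ on $\hat\Sigma\cap B_{2s}(p_0)$. By \eqref{harnack} with $t_0=1$, $\beta\le Cb(2)$. Put $d:=\dist(\cdot,\hat\Sigma)$. The flow is monotone, so $d\le\beta$ on $M_t\cap\clos B_s(p_0)$ for all $t\le1$. On the closure of these sets, for $-2/\lambda\le t\le1$, consider
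\[
f:=d-a_j-\beta\big(s^{-2}|p-p_0|^2+C_1(t+2/\lambda)\big).
\]
The set is empty at $t=-2/\lambda$, and $f\le0$ on $\pa B_s(p_0)$ and on the boundary of $M_t$. Since $\hat\Sigma$ is smooth and minimal there, $\Box d=-\tr_{TM_t}D^2d\le C(d+|\nabla d|^2)$. At a positive maximum of $f$ we would have $|\nabla d|\le2\beta/s$, and so $0\le\Box f\le(C-C_1)\beta$. Thus $f\le0$ if $C_1$ is large. It follows that $b(t_0)\le2a_j+Cb(2)(t_0+2/\lambda)$, and Lemma \ref{lem:approx}(4) gives the claim.

The function $b$ is increasing and $b(4)\to0$. The sets $\{t\in[2,4]:\exp(-2^{k+1})\le b(t)\le\exp(-2^k)\}$ are therefore intervals which cover $[2,4]$, and they are empty unless $k$ is large. Since $\sum k^{-2}<\infty$, one of them contains an interval $[t_1,t_1+4\tau]$ with $\tau=k^{-2}$. Let $I:=[t_1+\tau,t_1+2\tau]$. By the claim, $b'\ge e^{-2\ell}/8$ somewhere in $[t_0,t_1]$. Somewhere in $[t_1+3\tau,t_1+4\tau]$ we have $b'\le e^{-\ell}/\tau$ and $b\le e^{-\ell}$. As $1/\tau=o(\ell)$, the lemma follows from \eqref{harnack}.
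\end{proof}

\subsection{Logarithmic energy estimates}
We set
\[
\Lambda:=\ell/\tau,\qquad \varrho:=\exp(-\ell^{3/4}),\qquad R:=\ell^{-3/5},\qquad \theta:=e^{-\ell/8},
\]
so that
\begin{equation}\label{scales}
\Lambda R^2\to0,\qquad \sqrt\Lambda+\log(1/R)=o(\ell^{3/4}),\qquad \ell\theta/\varrho\to0 .
\end{equation}
Let $Q^i:=\{p\in Q:\dist(p,\pa Q)>i\sigma\}$ for $i=1,2,3$. Here $\sigma=\sigma_j\ge\sqrt\tau$ tends to zero so slowly that the boundary values of $u_j$ vanish at distance $\sigma$ or more from $\pa B$. For $t\in I$, $M_t$ is then the boundary of $K_t$ in $Q^1$.

To measure the distance from $\hat\Sigma$ we use a second flow. By Lemma \ref{lem:approx} we can choose $j'\gg j$ such that, for $t\in I$, the flow $M'_t:=M^{j'}_t$ is properly embedded in $Q^1$, lies there within distance $e^{-\ell}$ of $\hat\Sigma$, and misses $(\clos D_j)\times\R$ there. On $M_t\cap Q^2$, let $S$ and $S'$ be the functions of Lemma \ref{lem:S} for the flows $M_t$ and $M_t\cup M_t'$ in $Q^1$, with the present value of $\ell$.

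Fix a smaller concentric ball $B^\circ\Subset B$ and a point of $\Sigma\cap B^\circ$, which we take as the origin. Note that $I$, $\varrho$ and $R$ do not depend on this point. Fix $r_0$ with $B_{4r_0}\subset B^\circ\times(-1,1)$. We write
\[
\av{f}:=\frac1\tau\int_I\int_{M_t}f\,d\Ha^m\,dt ,
\]
and we use two kinds of cut-off functions $0\le\zeta\le1$, each with an associated number $\cE$:
\begin{itemize}
\item $\zeta=1$ on $B_r$, $\spt\zeta\subset B_{2r}$, $|D\zeta|\le2/r$, where $r\in[\varrho,r_0]$; here $\cE:=r^{m-2}+\Lambda r^m$;
\item $\zeta=1$ on $Q^3$, $\spt\zeta\subset Q^2$, $|D\zeta|\le2/\sigma$; here $\cE:=\Lambda$, and we put $r:=1$.
\end{itemize}
In both cases $\av{|D\zeta|^2}\le C\cE$. Suppose that $f$ is locally Lipschitz, $|f|\le C\ell$, and $f=0$ where $H\ge\theta$. Integrating the identity $\frac{d}{dt}\int\zeta^2f=\int(\zeta^2\pa_tf-fH\,D\zeta^2\cdot\nu-fH^2\zeta^2)$ over $I$, we find
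\begin{equation}\label{time}
|\av{\zeta^2\pa_tf}|\le C\Lambda r^m .
\end{equation}
The same holds with $\psi(p/r)$ in place of $\zeta^2$, for a fixed $\psi\in C_c^1(\R^{n+2})$ and $r\in[\varrho,R]$.

Let $F_0:=\dist(\ell^{-1}\log H,[-3,-\frac12])$. Let $\chi\in[0,1]$ be a fixed smooth function of $\ell^{-1}\log H$, equal to $1$ where $F_0\le\frac1{16}$ and to $0$ where $F_0\ge\frac18$. Finally, put
\[
\fe:=\big(|A|^2+|\nabla\log H|^2\big)\one_{\{e^{-4\ell}<H<\theta\}} .
\]
By \eqref{evol},
\begin{equation}\label{logH}
\Box\log H=|A|^2+|\nabla\log H|^2,\qquad |\nabla\chi|^2\le C\ell^{-2}\fe,\qquad |\Box\chi^2|\le C\ell^{-1}\fe .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $f$ be $-\log(1/S+\eps)$ or $-\log(1/S'+\eps)$, where $\eps\in\{e^{-\ell},\varrho\}$. Then
\begin{gather}
\av{\zeta^2\fe}+\theta^{-2}\av{\zeta^2|\nabla H|^2\one_{\{H<\theta\}}}\le C\cE,\label{E1}\\
\Box(\chi^2f)\le\chi^2|A|^2-\tfrac12\chi^2|\nabla f|^2+C\ell^{-1}\log(1/\eps)\,\fe,\label{E2}\\
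\av{\zeta^2\chi^2|\nabla f|^2}+\av{\zeta^2|\nabla(\chi^2f)|^2}\le C\cE.\label{E3}
\end{gather}
\end{lemma}

\begin{proof}
The function $g:=\log(\min\{H,\theta\}+e^{-4\ell})-\log(\theta+e^{-4\ell})$ is admissible in \eqref{time}, and
\[
\Box g\ge|\nabla g|^2+\frac{H}{H+e^{-4\ell}}|A|^2\one_{\{H<\theta\}}
\]
in the sense of distributions. Testing with $\zeta^2$ and absorbing the term $2\zeta\nabla\zeta\cdot\nabla g$ gives \eqref{E1}. Since $0\le f\le\log(1/\eps)$, the inequality \eqref{E2} follows from Lemma \ref{lem:S}, \eqref{logH} and the product rule. We test \eqref{E2} with $\zeta^2$, and use \eqref{time}, \eqref{E1} and $|\nabla(\chi^2f)|\le\chi|\nabla f|+C\sqrt\fe$. This gives \eqref{E3}.
\end{proof}

\subsection{The part of the flow which follows $\Sigma$}
We call $\Sigma$ \emph{indecomposable} if it is not the sum, as a varifold, of two stationary boundaries in $B$ which both meet $B^\circ$. Until the end of Section \ref{sec:cones} we assume that $\Sigma$ is indecomposable and that $y\in B^\circ$.

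\begin{proposition}\label{prop:good}
There are a set $I'\subset I$ with $|I'|/\tau\to1$ and, for $t\in I'$, relatively open sets $G_t\subset P_t\subset M_t\cap Q^3$ with the following properties.
\begin{enumerate}
\item $\chi=1$ on $G_t$, and $\chi=0$ on $M_t\cap Q^3\setminus P_t$.
\item Uniformly for $t\in I'$ and $r\in[\varrho,r_0]$,
\[
\Ha^{m-1}(B_r\cap\pa G_t)=o(r^{m-1}),\qquad \Ha^m(B_r\cap P_t\setminus G_t)=o(r^m).
\]
\item If $t_j\in I'$, $r_j\in[\varrho,R]$ and $r_j^{-1}\Sigma\to\bC$ along a subsequence, then $r_j^{-1}G_{t_j}\to\bC\times\R$ as varifolds along the same subsequence.
\end{enumerate}
Boundaries are taken relative to $M_t\cap Q^3$.
\end{proposition}

\begin{proof}
{\bf Step 1: definition of the sets.} Let
\[
F:=\max\Big\{F_0,\ -\frac1\ell\log\Big(\frac1S+e^{-\ell}\Big),\ \frac38+\frac1\ell\log\Big(\frac1{S'}+e^{-\ell}\Big)\Big\}.
\]
On $M_t\cap B_s(p_0)$ we have $F_0=0$ by Lemma \ref{lem:window}, and $S=2\ell$ by smooth convergence. There $M'_t$ is a graph which lies between $\hat\Sigma$ and $M_t$. The normal line to $M_t$ meets it within distance $2e^{-\ell/2}$, and so $S'\ge e^{\ell/2}$. Hence
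\begin{equation}\label{seed}
F=o(1)\qquad\text{on }M_t\cap B_s(p_0).
\end{equation}
Conversely, where $F<\frac1{16}$ we have $S\le2e^{\ell/16}$ and $S'>e^{5\ell/16}$. The larger of the two terms of $S'$ must then come from a point of $M_t'$ at distance at most $4e^{-5\ell/16}$. Thus
\begin{equation}\label{close}
S\le2e^{\ell/16},\qquad \dist(\cdot,\hat\Sigma)\le5e^{-5\ell/16}\qquad\text{on }\{F<\tfrac1{16}\}.
\end{equation}

Put $J:=|\nabla F|\one_{\{F<1/16\}}+|\nabla F_0|\one_{\{F_0<1/4\}}$. Lemma \ref{lem:energy} gives $\av{\zeta^2J^2}\le C\ell^{-2}\cE$. Therefore $\av{J\one_{B_r}}\le C\ell^{-1}r^{m-1}(1+r\sqrt\Lambda)$ for $r\in[\varrho,r_0]$, and $\av{J\one_{Q^3}}\le C\ell^{-1}\sqrt\Lambda$. With the weight $\Upsilon(p):=(|p|+\varrho)^{1-m}$, summation over dyadic scales yields
\[
\av{J\Upsilon\one_{Q^3}}\le C\ell^{-1}\big(\ell^{3/4}+\sqrt\Lambda\big)\le C\ell^{-1/4}.
\]
Let $I'$ be the set of times at which $\int_{M_t\cap Q^3}J\Upsilon\le\ell^{-1/8}$. For $t\in I'$ the coarea formula provides levels $c_1\in(\frac1{32},\frac1{16})$ and $c_2\in(\frac18,\frac14)$ such that the subsets $G_t:=\{F<c_1\}$ and $P_t:=\{F_0<c_2\}$ of $M_t\cap Q^3$ satisfy
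\begin{equation}\label{bdry}
\int_{\pa G_t\cup\pa P_t}\Upsilon\,d\Ha^{m-1}\le C\ell^{-1/8}.
\end{equation}
This proves (1) and the first half of (2). Note also that $H\le\theta$ on $P_t$. In the remaining steps $t_j\in I'$ is an arbitrary sequence, $G:=G_{t_j}$ and $P:=P_{t_j}$.

\smallskip
{\bf Step 2: the macroscopic scale.} Near $\Reg\hat\Sigma$ the convergence of $M_{t_j}$ is smooth, and the perimeter of $G$ tends to zero. So, along a subsequence, $\one_G$ tends locally in measure to $0$ or to $1$ over each component of $\Reg\Sigma\times(-1,1)$. Let $\Sigma_0$ and $\Sigma_1$ be the closures in $B$ of the corresponding unions of components of $\Reg\Sigma$. Since $M_{t_j}\to\hat\Sigma$ and $\Ha^n(\Sing\Sigma)=0$, we have $G\to\Sigma_1\times\R$ in $Q$, both as varifolds and as currents oriented by the outer normal.

The first variation and the boundary of $G$ tend to zero. Hence $\Sigma_1$ is stationary and carries a cycle of multiplicity one. By subtraction, the same holds for $\Sigma_0$. Such a cycle is the boundary in $B$ of an integer valued $BV$ function, and the set where this function is odd is a phase. So $\Sigma_0$ and $\Sigma_1$ are stationary boundaries. By \eqref{seed} we have $y\in\Sigma_1$, and indecomposability gives $\Sigma_0\cap B^\circ=\emptyset$. We conclude that
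\begin{equation}\label{macro}
G\to\hat\Sigma\ \text{ in }B_{4r_0},\qquad \Ha^m(B_{2r_0}\cap M_{t_j}\setminus G)\to0 .
\end{equation}
For $r\in[\varrho,r_0]$, the monotonicity formula for the varifold $V:=\var(P\setminus G,1)$ gives
\[
r^{-m}\|V\|(B_r)\le r_0^{-m}\|V\|(B_{r_0})+C\int_{B_{r_0}}\Upsilon\,d\|\delta V\| .
\]
By \eqref{bdry} and \eqref{macro} the right side tends to zero. This completes (2).

\smallskip
{\bf Step 3: small scales.} Let $\varrho\le r_j\to0$ and $r_j^{-1}\Sigma\to\bC$. By (2) and Allard's compactness theorem, a subsequence of $r_j^{-1}G$ converges to a stationary integral varifold $V$. We claim that $\|V\|\le\|\bC\times\R\|$. Let $\omega_m$ be the volume of the unit ball of $\R^m$, and consider balls of radius $\theta=e^{-\ell/8}$. By \eqref{close}, Remark \ref{rmk:graph} and the monotonicity formula for $\hat\Sigma$, we have in $B_{r_0}$
\[
\Ha^m(G\cap B_\theta(q))\le(1+o(1))\omega_m\theta^m\ \text{ for all }q,\qquad
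\Ha^m(\hat\Sigma\cap B_\theta(p))\ge(1-o(1))\omega_m\theta^m\ \text{ for }p\in G .
\]
For $0\le\phi\in C_c(\R^{n+2})$, Fubini's theorem then gives
\[
\int_G\phi(p/r_j)\le(1+o(1))\int_{\hat\Sigma}\ \sup_{p\in B_\theta(q)}\phi(p/r_j)\,d\Ha^m(q).
\]
Since $\theta/r_j\to0$, the claim follows. Thus $\bC\times\R-V$ is a stationary integral varifold whose tangent planes contain the position vector. Its density ratio at the origin is constant, and it is either $0$ or at least $1$.

Fix a smooth, radially non-increasing $\varphi\ge0$, supported in $B_1$ and constant near $0$, whose integral over a hyperplane through $0$ is one. The function
\[
\delta_j(r):=r^{-m}\Big(\int_{\hat\Sigma}\varphi(p/r)-\int_G\varphi(p/r)\Big)
\]
is continuous on $[\varrho,r_0]$. If $r_j\to0$, we have just seen that the limit points of $\delta_j(r_j)$ lie in $\{0\}\cup[1,\infty)$. If $r_j$ stays away from zero, $\delta_j(r_j)\to0$ by \eqref{macro}. By the intermediate value theorem, $\delta_j\to0$ uniformly. Hence $V=\bC\times\R$, which is (3).
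\end{proof}

\section{Tangent cones and regularity of indecomposable boundaries}\label{sec:cones}

Let $\cC$ be the set of all subsequential limits of $r_j^{-1}\Sigma$ with $r_j\in[\varrho_j,R_j]$. It is a non-empty set of tangent cones to $\Sigma$ at the origin.

\subsection{Stability and absence of classical singularities}

\begin{lemma}\label{lem:stab}
Let $\psi\in C_c^\infty(\R^{n+2})$. Let $g:=1$, or $g:=(1-(\nu\cdot e)^2)^{1/2}$ for a unit vector $e$. With $\xi:=\chi\,\psi(\cdot/r)$ we have, uniformly for $r\in[\varrho,R]$,
\[
\av{|A|^2g^2\xi^2}\le\av{|\nabla(g\xi)|^2}+o(r^{m-2}).
\]
\end{lemma}

\begin{proof}
Multiply the first equation in \eqref{logH} by $g^2\xi^2$, integrate by parts and complete the square. This gives the inequality with the error $\av{g^2\xi^2\pa_t\log H}$. We have $\chi^2\pa_t\log H=\pa_tX$, where $X$ is a function of $H$ with $|X|\le C\ell$ and $X=0$ for $H\ge\theta$. Moreover $|\pa_tg^2|\le2|\nabla H|$. Writing $g^2\pa_tX=\pa_t(g^2X)-X\pa_tg^2$ and using \eqref{time} and \eqref{E1}, we bound the error by $C\Lambda r^m+C\ell\theta r^{m-1}$. This is $o(r^{m-2})$ by \eqref{scales}.
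\end{proof}

\begin{proposition}\label{prop:cones}
For every $\bC\in\cC$, the varifold $\bC\times\R$ satisfies the hypotheses of Theorem \ref{thm:wic}. In particular $\bC$ is stable and $\Sing\bC$ is small.
\end{proposition}

\begin{proof}
Let $r=r_j$ be the corresponding scales. By \eqref{logH} and \eqref{E1}, for every fixed $K$,
\begin{equation}\label{gradchi}
\av{|\nabla\chi|^2\one_{B_{Kr}}}=o(r^{m-2}).
\end{equation}
So Lemma \ref{lem:stab} with $g=1$ and Proposition \ref{prop:good} give, for each $\psi$, times $t_j\in I'$ with
\[
\limsup_{j\to\infty}\int_{r_j^{-1}G_{t_j}}|A|^2\psi^2\le\int|\nabla\psi|^2\,d\|\bC\times\R\| .
\]
The identity which defines the weak second fundamental form \cite{Hut} holds on $r_j^{-1}G_{t_j}$ up to boundary terms that tend to zero. It passes to the limit on $\{\psi\ne0\}$, and the left side is lower semicontinuous. The multiplicity is constant on each component of the regular part, so we obtain the stability inequality.

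To exclude classical singularities we use a slicing argument, in the spirit of \cite{TW}. By \eqref{E1} we can choose $t_j\in I'$ such that the measures $|A|^2\Ha^m\mres r_j^{-1}G_{t_j}$ converge in $B_1$, along a subsequence, to a finite measure $\alpha$. If the cone $\bC\times\R$ has classical singularities, they contain an $(m-1)$-dimensional submanifold of $B_1$. Outside a set of dimension $m-2$ we have $\rho^{2-m}\alpha(B_\rho(q))\to0$ as $\rho\to0$. We blow up at a classical singularity $q$ with this property. A diagonal argument gives translated and dilated copies $N_i$ of the sets $G_{t_j}$ such that
\[
\int_{N_i\cap B_4}|A|\to0,\qquad \Ha^{m-1}(B_4\cap\pa N_i)\to0,
\]
and such that $N_i$ converges to a sum of at least three distinct half-hyperplanes, with multiplicities. We may take their common boundary to be $\{0\}\times\R^{m-1}\subset\R^2\times\R^{m-1}$. Two of them, with normals $\nu_1$ and $\nu_2$, are not parallel. Let $p_1,p_2$ be their points in $\mathbb S^1\times\{0\}$.

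Fix a small $\eps>0$ and $a\in\{1,2\}$. Let $\eta(p,\nu)\in[0,1]$ be smooth, equal to $1$ near $(p_a,\pm\nu_a)$, and supported within distance $\eps$ of these two points. Let $\pi$ be the projection onto $\nu_a^\perp$. The functions $v\mapsto\sum_{p\in N_i\cap\pi^{-1}(v)}\eta(p,\nu(p))$ have total variation at most $C(\eps)\int_{N_i\cap B_4}(1+|A|)+C\Ha^{m-1}(B_4\cap\pa N_i)$. Hence they converge in $L^1$ to their weak limit, which is positive near $p_a$. Together with the coarea inequality, this shows that for large $i$ there is $v'\in\R^{m-1}$ with $|v'|<\eps$ such that the plane $\Pi:=\R^2\times\{v'\}$ has three properties:
\begin{itemize}
\item for $a=1,2$, it contains a point of $N_i\cap B_\eps(p_a)$ at which $\nu$ is within $\eps$ of $\pm\nu_a$;
\item it misses $B_4\cap\pa N_i$;
\item $\int_{\Pi\cap N_i\cap B_4}|A|\,d\Ha^1<\eps$.
\end{itemize}
Follow $\Pi\cap N_i$ in both directions from each of the two points. The normal stays within $2\eps$ of $\pm\nu_a$, so the intersection remains transversal. We obtain two arcs which cross the disk of radius $2$ and are $C\eps$-close to two different lines through its center. These arcs meet. At a common point the embedded hypersurface $N_i$ would have two different tangent planes, a contradiction.
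\end{proof}

\subsection{Planes have multiplicity one}

\begin{proposition}\label{prop:one}
If some $\bC\in\cC$ is supported in a hyperplane, then $0\in\Reg\Sigma$.
\end{proposition}

\begin{proof}
The density $\Theta$ of $\Sigma$ at $0$ is then an integer. By Allard's theorem it suffices to exclude $\Theta\ge2$. We pass to the subsequence of indices $j$ which produces $\bC$. By Proposition \ref{prop:cones} and the last part of Theorem \ref{thm:wic}, a cone in $\cC$ which is close to a hyperplane of multiplicity $\Theta$ is itself such a hyperplane. Since $r\mapsto r^{-1}\Sigma$ is continuous, along our subsequence \emph{every} limit with $r_j\in[\varrho,R]$ is a hyperplane of multiplicity $\Theta$.

\smallskip
{\bf Step 1: the curvature is small.} We claim that
\begin{equation}\label{smallA}
\av{\chi^2|A|^2\one_{B_r}}=o(r^{m-2})\qquad\text{uniformly for }r\in[\varrho,R].
\end{equation}
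This is a version of Schoen's inequality \cite{SS}. It is enough to consider scales $r=r_j$ for which $r^{-1}\hat\Sigma$ converges. Let $e$ be the normal of the limit, $v:=\nu\cdot e$ and $g:=\sqrt{1-v^2}$. Take $\psi=1$ on $B_1$ in Lemma \ref{lem:stab}. Since $\Delta v=\nabla H\cdot e-|A|^2v$,
\[
\int|\nabla(g\xi)|^2=\int g^2|\nabla\xi|^2+\int\xi^2\big(|\nabla g|^2+|\nabla v|^2-|A|^2v^2+v\,\nabla H\cdot e\big).
\]
Let $\kappa$ be a principal curvature of largest modulus. Then $|\nabla g|^2+|\nabla v|^2\le\kappa^2$ almost everywhere, because $|\nabla v|\le|\kappa|g$. From $(H-\kappa)^2\le(m-1)(|A|^2-\kappa^2)$ we get $|A|^2\le(2m-1)(|A|^2-\kappa^2)+2H^2$. Therefore
\[
\av{\xi^2|A|^2}\le C\av{g^2|\nabla\xi|^2}+C\av{\xi^2(|\nabla H|+H^2)}+o(r^{m-2}).
\]
The first term is $o(r^{m-2})$ by \eqref{gradchi} and Proposition \ref{prop:good}, since $g$ vanishes on the limit. The second is $o(r^{m-2})$ by \eqref{E1}. This proves \eqref{smallA}.

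\smallskip
{\bf Step 2: a mean value inequality.} Let $f:=-\chi^2\log(1/S+\varrho)$, so that $0\le f\le\ell^{3/4}$. With $\varphi$ as in the proof of Proposition \ref{prop:good}, put
\[
\Psi(r):=r^{-m}\av{f\,\varphi(\cdot/r)} .
\]
We apply the divergence theorem on $M_t$ to the field $f\varphi(p/r)\,p$ and discard the non-negative term containing $(p\cdot\nu)^2$, as in the monotonicity formula. This gives
\begin{equation}\label{mono}
r\Psi'(r)\ge r^{-m}\av{\varphi(\cdot/r)\,\nabla f\cdot p}-C\ell\theta r .
\end{equation}
For $r\in[R,r_0]$, \eqref{E3} then yields $r\Psi'(r)\ge-C(1+r\sqrt\Lambda)$.

For $r\in[\varrho,R]$ we integrate by parts once more. There is a smooth $\tilde\varphi\ge0$, supported in $B_1$, with $D\tilde\varphi(p)=-\varphi(p)\,p$. By \eqref{E2} with $\eps=\varrho$, and then \eqref{time}, \eqref{smallA} and \eqref{E1},
\begin{align*}
\av{\varphi(\cdot/r)\,\nabla f\cdot p}&\ge r^2\big\langle\tilde\varphi(\cdot/r)\big(\pa_tf-\chi^2|A|^2-C\ell^{-1/4}\fe\big)\big\rangle\\
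&\ge-r^m\big(C\Lambda R^2+o(1)+C\ell^{-1/4}\big).
\end{align*}
So $r\Psi'(r)\ge-o(1)$ uniformly on $[\varrho,R]$. Integrating over both ranges and using \eqref{scales}, we find
\[
\Psi(\varrho)\le\Psi(r_0)+o(1)\log(1/\varrho)+C\big(\log(1/R)+\sqrt\Lambda\big)=\Psi(r_0)+o(\ell^{3/4}).
\]
Near any compact subset of $Q\cap\Reg\hat\Sigma$ we eventually have $S=2\ell$, and so $f\le\log(2\ell)$. By Lemma \ref{lem:approx}(2), the remaining part of $M_t\cap B_{r_0}$ has arbitrarily small area if this compact set is large. Thus $\Psi(r_0)=o(\ell^{3/4})$, and
\begin{equation}\label{upper}
\Psi(\varrho)=o(\ell^{3/4}).
\end{equation}

\smallskip
{\bf Step 3: conclusion.} For $t\in I'$, Proposition \ref{prop:good} gives $\varrho^{-m}\int_{G_t}\varphi(p/\varrho)=\Theta+o(1)$. Fix a small $\delta>0$. By Remark \ref{rmk:graph}, the set $\{S\le\delta/\varrho\}$ contributes at most $5/4$ to this quantity. On the rest of $G_t$ we have $f\ge\ell^{3/4}-\log(1+1/\delta)$. If $\Theta\ge2$, it follows that $\Psi(\varrho)\ge\frac12\ell^{3/4}$ for large $j$, contrary to \eqref{upper}.
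\end{proof}

\subsection{Dimension of the singular set}
We control only some of the tangent cones at each point. This suffices because the ranges $[\varrho_j,R_j]$ are very long and are the same for all points.

\begin{proposition}\label{prop:dim}
The set $B^\circ\cap\Sing\Sigma$ is small.
\end{proposition}

\begin{proof}
Let $x\in B^\circ\cap\Sing\Sigma$, and define $\cC$ with $x$ as origin. By Proposition \ref{prop:one}, no $\bC\in\cC$ is planar. The set where the density of $\bC$ is at least its value at $0$ is a linear subspace along which $\bC$ is invariant, and it therefore lies in $\Sing\bC$. If $n\le6$, this contradicts Proposition \ref{prop:cones}. If $n\ge7$, the subspace has dimension at most $n-7$.

Let $n\ge7$, let $\Theta(\cdot)$ be the density of $\Sigma$, and fix $\gamma>0$ and $\eta\in(0,1)$. By compactness and upper semicontinuity of the density, for each $x$ as above there are $\eps>0$ and $j_0$ with the following property. For $j\ge j_0$ and $r\in[\varrho_j,R_j]$, the set $B_r(x)\cap\{\Theta\ge\Theta(x)-\eps\}$ lies within distance $\eta r$ of an affine space of dimension $n-7$. We split $B^\circ\cap\Sing\Sigma$ into countably many sets $Y$, on each of which $\eps$ and $j_0$ can be taken constant and $\Theta$ oscillates by less than $\eps$. For $x\in Y$ and $r$ as above, $Y\cap B_r(x)$ is covered by $C(n)\eta^{7-n}$ balls of radius $\eta r$ centered in $Y$.

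Choose $\eta$ with $C(n)\eta^{\gamma/2}\le1$. Cover $Y$ by $CR_j^{-n-1}$ balls of radius $R_j$ centered in $Y$, and refine the cover $i$ times, where $\varrho_j\le\eta^iR_j<\varrho_j/\eta$. The sum of the final radii, each raised to the power $n-7+\gamma$, is at most
\[
CR_j^{-n-1}\eta^{i\gamma/2}\le CR_j^{-n-1}\Big(\frac{\varrho_j}{\eta R_j}\Big)^{\gamma/2}\to0 .
\]
Hence $\Ha^{n-7+\gamma}(Y)=0$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Take $B^\circ\Subset B\Subset W$ as in Section \ref{sec:slow}, centered at a point of $\Gamma$. By the monotonicity formula, a stationary boundary in $B$ which meets $B^\circ$ has area bounded below. So we can write $\Gamma\cap B$ as a sum of the largest possible number of such boundaries. Each summand is indecomposable. By Proposition \ref{prop:dim} its singular set in $B^\circ$ is small, and by Proposition \ref{prop:cones} it has tangent cones as claimed. It remains to prove that the summands are disjoint in $B^\circ$.

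Suppose that two of them meet there. Then they meet at a point which is regular for both. This is clear if $n\le6$, and it follows from Theorem \ref{thm:ilm} if $n\ge7$. They do not coincide near this point, since $\Gamma$ has unit density. If they are tangent there, the difference of their graph functions is a non-zero solution of a linear elliptic equation which vanishes at an interior point. It changes sign by the strong maximum principle, and by Hopf's lemma it has a zero with non-zero gradient. In all cases the two summands cross transversally somewhere.

Let $\Sigma$ be their union in a small ball $B'$ about such a point, with $\Ha^n(\Gamma\cap\pa B')=0$. It is a stationary boundary in $B'$, and a phase consists of two opposite open wedges. Let $Z$ be one of them. We apply Lemma \ref{lem:approx} in $B'$ and choose $t_j\in[1,4]$ at which the integral of $H$ tends to zero. The hypersurfaces $M^j_{t_j}\cap(Z\times\R)$ eventually have no boundary in any compact subset of $B'\times(-1,1)$. They converge to $\pa Z\times\R$ smoothly away from the edge, and no area concentrates on the edge. So $B'\cap\pa Z$ is stationary. This is false, because the conormals of its two faces do not cancel.
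\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that for each $i$ there is $t_i>0$ with $\|V^i_{t_i}\|(U)=\Ha^n(\Gamma)$. By Theorem \ref{thm:exist}(3), condition \eqref{pinned} holds with $W=U$ and $T=\min\{t_1,t_2\}$. Then $\Sing\Gamma$ is small, contrary to the hypothesis. So one of the two flows is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By the proof of Theorem \ref{thm:A}, it remains to show that $\Gamma$ is dynamically stable in two cases:
\begin{itemize}
\item[(i)] $\clos\Gamma$ is a smooth compact hypersurface with boundary $\pa\Gamma$;
\item[(ii)] $U=B_1$, and $\Gamma$ is the part in $U$ of the product of the Simons cone with $\R^{n-7}$.
\end{itemize}
Let $\{V_t\}$ start from $\Gamma$. In case (i) put $Z:=\clos\Gamma$. In case (ii) let $Z$ be the product with $\R^{n-7}$ of the closed region between two leaves, one on each side, of the minimal foliation of the complement of the Simons cone \cite{BDG,HS}.

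Near $Z\cap\clos U$ the function $f:=\dist(\cdot,Z)^2$ is $C^{1,1}$, and almost everywhere
\begin{equation}\label{barrier}
\tr_\Pi D^2f\ge-Cf\qquad\text{for every $n$-plane }\Pi .
\end{equation}
Indeed, if the nearest point is an interior point of a minimal hypersurface, $D^2f$ has the eigenvalue $2$ and $n$ small eigenvalues with sum $O(f)$. If the nearest point lies on $\pa\Gamma$ in case (i), the eigenvalue $2$ is double and the others are small. We compose $f$ with a smooth non-decreasing function which is the identity near $0$ and is constant above a small level. Then \eqref{barrier} holds near $\clos U$ with a larger $C$, and it is preserved by mollification.

Let $\eta>0$, and let $\tilde f$ be a mollification with $|\tilde f-f|<\eta$. The function $\phi:=(e^{-Ct}\tilde f-\eta)_+^3$ vanishes near $\clos\Gamma$. The flow is supported in $\conv(\clos\Gamma)$, which meets $\pa U$ only in $\pa\Gamma$. So $\phi$ can be used in \eqref{brakke}. Since $\int D\phi\cdot h\,d\|V_t\|=-\int\tr_\Pi D^2\phi\,dV_t$, we get $\|V_t\|(\phi)=0$. Letting $\eta\to0$ gives $\spt\|V_t\|\subset Z$. In case (ii) we let the leaves tend to the cone. In both cases, $\spt\|V_t\|\subset\Gamma$.

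For a.e.\ $t$ the vector $h$ is normal, by Brakke's perpendicularity theorem \cite[Chapter 5]{Bra}. So the multiplicity of $V_t$ is constant on each component of $\Reg\Gamma$, and $h=0$. By \eqref{brakke}, $\|V_t\|$ is non-increasing, and the multiplicities are $0$ or $1$. In case (i) the components have non-empty, mutually disjoint boundaries. In case (ii) there is only one component. The boundary condition in \eqref{fixed} therefore excludes the value $0$. So $\|V_t\|=\|V_0\|$ for a.e.\ $t$, and by monotonicity for all $t$.
\end{proof}

We close with two remarks.

\begin{remark}
The flow in Theorem \ref{thm:A} can be chosen so that it leaves $\Gamma$. By Theorem \ref{thm:reg}, for one of the two indices $|E_i\setminus E_i(t)|>0$ for all $t>0$. If $\spt\|V^i_t\|$ stayed in $\Gamma$ on an interval $[0,t_1]$, each $E_i(t)$ would be a union of components of $E_i$ by Theorem \ref{thm:exist}(1). By the continuity in Theorem \ref{thm:exist}(2), it would then be equal to $E_i$.
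\end{remark}

\begin{remark}\label{rmk:open}
Two parts of the question in \cite{ST21} remain open. For $n\ge7$ we have not shown that a dynamically stable $\Gamma$ minimizes area near its singular points. For three or more phases one expects dynamical stability to imply Plateau's laws when $n=2$. Our proof depends on the positive solution $H$ of the linearized equation, and we do not know a substitute for it in the presence of triple junctions.
\end{remark}

\end{document}
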